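\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The cubic NLS in $M_{p,q}(\R)$]{the sharp range of global wellposedness for the one-dimensional cubic NLS in the modulation spaces $M_{p,q}(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $1\le p\le\infty$, $1\le q<\infty$ for which the focusing and the defocusing cubic Schr\"odinger equation on the line are well posed in $M_{p,q}$. If $q\le2$ or $\frac1p+\frac1q>\frac12$, both equations are globally well posed for data of any size. In all other cases the solution map is discontinuous already on Schwartz functions. The admissible range contains $M_{p,p'}$ for every $2\le p\le\infty$ and the space $M_{\infty,2}$ of rough non-decaying functions. The proof combines trilinear estimates with a frequency-localized conservation law and, for $p=\infty$, with a maximum principle in the spectral parameter.
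\end{abstract}

\maketitle

\section{introduction and main result}

This paper concerns the Cauchy problem
\begin{equation}\label{nls}
\begin{cases} iu_t+u_{xx}+2\sigma|u|^2u=0, & (t,x)\in\R^2,\\ u(0,x)=u_0(x), & x\in\R,\end{cases}
\end{equation}
with $u_0$ in a modulation space $M_{p,q}$. The sign $\sigma=1$ is focusing, $\sigma=-1$ is defocusing, and the factor $2$ is a normalization. Local wellposedness is known for $q=1$ \cite{BO}, for $p=2$, $q<\infty$ \cite{Guo}, and more generally for $\frac1q>|1-\frac2p|$ and on the segment $\frac1q=1-\frac2p$, $p\ge4$ \cite{K1,Sch}; see also \cite{CHKP2}. Chaichenets, Hundertmark, Kunstmann and Pattakos \cite{CHKP} constructed global solutions for large data in $M_{p,p'}$ with $2<p<\frac{35}{17}$. Oh and Wang \cite{OW} proved global wellposedness in $M_{2,q}$, $2\le q<\infty$. Further global results, for part of the range $p\le2$ and, in the defocusing case with extra derivatives, for $2<p<\infty$, are in \cite{K1,Sch}. Two recent papers reach $p=\infty$. Kotani, Wang, Xu and Zhang \cite{KWXZ} treat both signs for data with five derivatives in $M_{\infty,1}$. Klaus \cite{K2} treats the defocusing equation in $M_{\infty,1}$ itself and leaves the focusing case open. Here we settle the question for both signs and all exponents with $q<\infty$.

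We first fix notation. For a nonzero window $g$ in the Schwartz class $\cS$ let
\[
V_gf(y,\xi)=\int_\R e^{-i\xi x}\overline{g(x-y)}f(x)\,dx .
\]
Choose $\varphi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\varphi(\cdot-k)=1$, let $\Box_k$ be the Fourier multiplier with symbol $\varphi(\cdot-k)$, and put $P_J=\sum_{|k|\le J}\Box_k$. Feichtinger's space $M_{p,q}$ consists of the $f\in\cS'$ for which
\[
\|f\|_{M_{p,q}}=\big\|\|\Box_kf\|_p\big\|_{\ell^q_k}\sim\big\|\|V_gf(y,\xi)\|_{L^p_y}\big\|_{L^q_\xi}
\]
is finite; see \cite{Gr,K1}. It grows with $p$ and with $q$. We write $U(t)=e^{it\partial_x^2}$ and $\br{x}=(1+x^2)^{1/2}$. The spectrum of a function is the support of its spatial Fourier transform.

The cube of an element of $M_{p,q}$ need not be defined, so we specify what a solution is.

\begin{definition}\label{defsol}
Let $q<\infty$ and $0<\tau\le1$. For $h:[0,\tau]\to L^p$ put
\[
\tn{h}_p=\sup_t\|h(t)\|_p+\tau^{1/2}\sup_{t\ne t'}\frac{\|h(t)-h(t')\|_p}{|t-t'|^{1/2}} .
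\]
The Banach space $X_\tau=X^{p,q}_\tau\subset C([0,\tau];M_{p,q})$ is defined by the norm
\[
\big\|\tn{\Box_kv}_p\big\|_{\ell^q_k}\quad\text{if }q\le2,\qquad
\inf\Big\{\sum_{j\in\Z}\|f_j\|_{M_{p,q}}: v(t)=\sum_{j\in\Z}e^{ijt}f_j\text{ on }[0,\tau]\Big\}\quad\text{if }q>2 .
\]
A function $u\in C([0,T];M_{p,q})$ is a solution if $[0,T]$ is a finite union of intervals $[t_0,t_0+\tau]$ on which $v(t)=U(-t)u(t_0+t)$ belongs to $X_\tau$ and
\[
v(t)=u(t_0)+2i\sigma\lim_{J\to\infty}\int_0^tU(-t')\big(|P_Ju|^2P_Ju\big)(t_0+t')\,dt' .
\]
Negative times are handled by the symmetry $u(t)\mapsto\overline{u(-t)}$.
\end{definition}

For $q=1$ the last formula is the usual Duhamel formula, and uniqueness holds in all of $C([0,T];M_{p,1})$ because $M_{p,1}$ is an algebra. The main result is the following.

\begin{theorem}\label{main}
Let $\sigma=\pm1$, $1\le p\le\infty$ and $1\le q<\infty$.

\textup{(a)} Suppose that $q\le2$ or $\frac1p+\frac1q>\frac12$. Then for every $u_0\in M_{p,q}$ the problem \eqref{nls} has a unique global solution $u\in C(\R;M_{p,q})$. For every $T>0$ the map $u_0\mapsto u\in C([-T,T];M_{p,q})$ is Lipschitz on bounded sets. If moreover $2\le p<\infty$ and $q\ge2$, then
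\[
\|u(t)\|_{M_{p,q}}\le C\big(1+|t|+\|u_0\|_{M_{p,q}}\big)^C,\qquad C=C(p,q).
\]

\textup{(b)} Suppose that $q>2$ and $\frac1p+\frac1q\le\frac12$. Then there are Schwartz solutions $u,u_n$ such that $u_n(0)\to u(0)$ in $M_{p,q}$, while for no $t\in(0,1]$ does $u_n(t)$ converge to $u(t)$ in $\cS'$.
\end{theorem}

\begin{remark}
Part (a) covers $M_{p,p'}$ for all $2\le p\le\infty$. The data classes of \cite{CHKP} lie in $L^2+M_{r,r'}\subset M_{r,2}$, so they are covered with no restriction on their parameters. The case $(p,q)=(\infty,1)$, $\sigma=1$ is the one left open in \cite{K2}. The space $M_{\infty,2}$ contains every bounded function that is uniformly H\"older continuous of order greater than $\frac12$. It also contains $L^2(\R)+L^2(\mathbb T)$; compare the defocusing result in $H^1(\R)+H^s(\mathbb T)$, $s>\frac32$, of \cite{KK}.
\end{remark}

\begin{remark}
For $q=\infty$ the group $U(t)$ is not strongly continuous, and $M_{p,\infty}$ contains the Dirac mass, for which the problem is ill posed \cite{KPV}. The proof of (b) also works for $q=\infty$, $p\ge2$. We do not claim that our bounds on the growth in time are optimal.
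\end{remark}

\begin{remark}
The proof has three ingredients. The first is a local theory in the whole range of (a). For $q\le2$ it uses differentiation by parts, as in \cite{CHKP2}. The second is a bound for the modulation norm, averaged over long spatial windows, which holds as long as a rescaled solution is small. Conserved quantities at boosted spectral parameters come from \cite{KVZ,OW}, and their local form from \cite{HKV}. The scheme of combining densities built from Weyl ratios at several spectral heights, integrating them over long windows and rescaling is that of Klaus \cite{K2}, in the defocusing case. These two ingredients suffice for $p<\infty$.

At $(p,q)=(\infty,2)$ rescaling gains nothing, and the third ingredient supplies the missing smallness. We estimate a subharmonic function of the spectral parameter on a fixed line, where no smallness at later times is needed, and then apply the maximum principle. This works for both signs. The concave bound \eqref{concave} that results plays a role similar to the saturation in \cite{K2}. Part (b) follows the method of Bejenaru and Tao \cite{BT}.
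\end{remark}

\section{preliminaries}

We use the following standard facts. For $q<\infty$ the group $U(t)$ is strongly continuous on $M_{p,q}$, functions with compact spectrum are dense, and $\cS$ is dense if also $p<\infty$. The space $M_{\infty,1}\subset L^\infty$ is an algebra. Schwartz data give global solutions in $C^\infty(\R;\cS)$; see \cite{Tao}. If $f$ has spectrum in $[k-3,k+3]$ and $|t|\le\pi$, integration by parts in the kernel gives
\begin{equation}\label{kernel}
|U(t)f(x)|\lesssim f^*(x-2kt),\qquad f^*=|f|*\br{\cdot}^{-2}.
\end{equation}

We begin with the local theory. For functions with compact spectrum put
\[
\cN_t(f_1,f_2,f_3)=U(-t)\big[U(t)f_1\,\overline{U(t)f_2}\,U(t)f_3\big],\qquad
\cI(v_1,v_2,v_3)(t)=\int_0^t\cN_{t'}(v_1,v_2,v_3)\,dt',
\]
where the $v_i$ are evaluated at $t'$. Let $(p,q)$ be as in Theorem \ref{main}(a) and let $p_0=\max(p,2)$. The lifespan in $E=M_{p,q}$ will be controlled by the larger space
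\[
E_0=M_{\infty,2}\ \text{ if }q\le2,\qquad E_0=M_{p_0,q}\ \text{ if }q>2 .
\]
For $0<\eta\le1$ we define an equivalent norm $\|v\|_{\tau,\eta}$ on $X_\tau$. If $q\le2$ it is $\|v\|_{X^{\infty,2}_\tau}+\eta\|v\|_{X^{p,q}_\tau}$. If $q>2$ it is the infimum in Definition \ref{defsol}, taken with $\|f_j\|_{E_0}+\eta\|f_j\|_E$ in place of $\|f_j\|_E$.

\begin{proposition}\label{tri}
There is $\theta>0$, equal to $\frac12$ if $q\le2$, such that $\cI$ extends continuously to $X_\tau$ and, uniformly in $\tau,\eta\in(0,1]$,
\[
\|\cI(v_1,v_2,v_3)\|_{\tau,\eta}\lesssim\tau^\theta\prod_{i=1}^3\|v_i\|_{\tau,\eta}.
\]
\end{proposition}

\begin{proof}
Since $P_Jv\to v$ in $X_\tau$, we may assume that all spectra are compact. We split the $i$-th input into blocks with spectrum in $[k_i-1,k_i+1]$ and write
\[
m=k_1-k_2,\qquad n=k_3-k_2,\qquad k=k_1-k_2+k_3 .
\]
The output of three blocks has spectrum in $[k-3,k+3]$. The trilinear symbol of $\cN_t$ is $e^{2it\alpha\beta}$, where $\alpha=\xi_1-\xi_2$ and $\beta=\xi_3-\xi_2$. On the cube $|\xi_i-k_i|\le2$ we have $|\alpha-m|,|\beta-n|\le4$. If $\frac1p=\sum\frac1{p_i}$, a trilinear multiplier maps blocks in $L^{p_1}\times L^{p_2}\times L^{p_3}$ to $L^p$, with norm bounded by the $C^4$ norm of its symbol on this cube. To see this, cut the symbol off smoothly and write it as a Fourier integral.

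\smallskip
\emph{The case $q\le2$.} Let $v_i$ be blocks with $\tn{v_i}_{p_i}=1$ and let $G=\cI(v_1,v_2,v_3)$. We claim that
\begin{equation}\label{block1}
\tn{G}_p\lesssim\tau^{1/2},\qquad\text{and}\qquad \tn{G}_p\lesssim\tau^{1/2}|mn|^{-1/2}\quad\text{if }|m|,|n|\ge5 .
\end{equation}
Let $0\le t_1<t_2\le\tau$ and $d=t_2-t_1$. By \eqref{kernel} and H\"older's inequality, $\|G(t_2)-G(t_1)\|_p\lesssim d$. This gives the first bound. For the second put $h=|mn|^{-1}$. We have to show that $\|G(t_2)-G(t_1)\|_p\lesssim(dh)^{1/2}$, and we may assume $d>h$.

Let $\tilde v_i$ be the piecewise linear interpolant of $v_i$ on a uniform grid in $[t_1,t_2]$ of mesh comparable to $h$. Then
\[
\|v_i-\tilde v_i\|_{p_i}\lesssim(h/\tau)^{1/2},\qquad\|\partial_t\tilde v_i\|_{p_i}\lesssim(h\tau)^{-1/2}.
\]
Replacing $v_i$ by $\tilde v_i$ costs $O(d(h/\tau)^{1/2})$. Next, $\cN_t$ is the time derivative of the operator with symbol $e^{2it\alpha\beta}/(2i\alpha\beta)$. That operator has norm $O(h)$, by \eqref{kernel} and the multiplier bound applied to $1/(\alpha\beta)$. Integration by parts therefore bounds the remaining integral by $O(h+hd(h\tau)^{-1/2})$. As $h<d\le\tau$, all these terms are $O((dh)^{1/2})$, and \eqref{block1} follows.

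For general $v_i$ put $a^i_k=\tn{\Box_kv_i}_\infty$ and $b^i_k=\tn{\Box_kv_i}_p$. For the terms with $|m|\le4$ we take $(p_1,p_2,p_3)=(\infty,\infty,p)$ and use the Cauchy--Schwarz inequality in $k_2$. They contribute $O(\tau^{1/2}\|a^1\|_2\|a^2\|_2\|b^3\|_q)$. The terms with $|n|\le4$ are symmetric. For the others we need the bound
\begin{equation}\label{discrete}
\Big\|\sum_{k_1-k_2+k_3=k}\frac{c^1_{k_1}c^2_{k_2}c^3_{k_3}}{\br m^{1/2}\br n^{1/2}}\Big\|_{\ell^q_k}\lesssim\prod_{i=1}^3\|c^i\|_{r},\qquad\frac3r=1+\frac1q,\quad1\le q\le2,
\end{equation}
for nonnegative sequences. By multilinear interpolation it suffices to treat $q=1$ and $q=2$.

If $q=1$, convolution with $\br\cdot^{-1/2}$ maps $\ell^{3/2}$ to $\ell^6$ by the Hardy--Littlewood--Sobolev inequality, and we finish with H\"older's inequality in $k_2$. If $q=2$, we test against $c\in\ell^2$ and use the Cauchy--Schwarz inequality with the weight $\Omega=\br{m+n}^{1/2}\br{m-n}^{-1/2}$. The square of the resulting form is at most
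\[
\Big(\sum_{k_2,m,n}\frac{\Omega\,(c_{k_2+m+n}\,c^2_{k_2})^2}{\br m^{1/2}\br n^{1/2}}\Big)
\Big(\sum_{k_2,m,n}\frac{\Omega^{-1}(c^1_{k_2+m}\,c^3_{k_2+n})^2}{\br m^{1/2}\br n^{1/2}}\Big).
\]
Fix $d=m+n$ in the first sum and $d=m-n$ in the second. Both are then controlled by the elementary bound $\sum_m(\br m\br{m-d}\br{2m-d})^{-1/2}\lesssim\br d^{-1/2}$. This proves \eqref{discrete}.

Now take $p_i=3p$. We have $\tn{\Box_kv_i}_{3p}\lesssim c^i_k:=(b^i_k)^{1/3}(a^i_k)^{2/3}$ and $\|c^i\|_r\le\|b^i\|_q^{1/3}\|a^i\|_2^{2/3}$. With the inequality between geometric and arithmetic means we obtain
\[
\|\cI(v_1,v_2,v_3)\|_{X_\tau^{p,q}}\lesssim\tau^{1/2}\sum_i\|v_i\|_{X_\tau^{p,q}}\prod_{j\ne i}\|v_j\|_{X_\tau^{\infty,2}} .
\]
Adding $\eta$ times this estimate to the same estimate for $(\infty,2)$ completes the first case.

\smallskip
\emph{The case $q>2$.} Let $\theta=\frac14\big(\frac2{p_0}+\frac2q-1\big)\in(0,1)$. Fix $\chi\in C_c^\infty(-\pi,\pi)$ with $\chi=1$ on $[0,1]$. For time-independent $f_i$ expand $\chi(t)\cN_t(f_1,f_2,f_3)=\sum_{l\in\Z}e^{ilt}\mathcal F_l$ on $[-\pi,\pi]$. The main point is that
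\begin{equation}\label{coeff}
\|\mathcal F_l\|_E\lesssim\br l^{-\theta}\sum_i\|f_i\|_E\prod_{j\ne i}\|f_j\|_{E_0}.
\end{equation}
By symmetry we consider only blocks with $|m|\le|n|$. Put $W=\br{(l-2mn)/\br n}^{-1}$. We first show that for such blocks
\begin{equation}\label{block2}
\|\mathcal F_l\|_p\lesssim\br n^{-2/p_0}W^3\sum_i\|f_i\|_p\prod_{j\ne i}\|f_j\|_{p_0}.
\end{equation}
The symbol of $\mathcal F_l$ is $(2\pi)^{-1}\hat\chi(l-2\alpha\beta)$. If $|l-2mn|>100\br n$, its $C^4$ norm on the cube is $O(\br n^4|l-2mn|^{-8})$, and \eqref{block2} follows from Bernstein's inequality. Otherwise $W\sim1$, and \eqref{kernel} gives $\|\mathcal F_l\|_p\lesssim\|Z\|_p$, where
\[
Z(x)=\int_{-\pi}^\pi f_1^*(x+2nt)\,f_2^*(x+2(m+n)t)\,f_3^*(x+2mt)\,dt .
\]
If $n=0$ we use H\"older's and Bernstein's inequalities, so let $n\neq0$. For $p\ge2$ the first factor has $L^{p'}_t$ norm $O(|n|^{-1/p}\|f_1\|_p)$ for every $x$. By a change of variables, the product of the other two has $L^p_{t,x}$ norm $O(|n|^{-1/p}\|f_2\|_p\|f_3\|_p)$. H\"older's inequality in $t$ gives \eqref{block2}.

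For $p<2$ choose $i=3$ if $|m|\le|n|/2$ and $i=2$ otherwise. Relative to the $i$-th factor, the other two move with speed at least $|n|$. The Cauchy--Schwarz inequality in $t$ then gives $\|Z\|_1\lesssim|n|^{-1}\|f_i^*\|_1\prod_{j\ne i}\|f_j\|_2$. Interpolation in $f_i^*$ with the case $p=2$ proves \eqref{block2}.

Since $\br l\lesssim\br n^2/W$, we have $\br n^{-2/p_0}W^3\lesssim\br l^{-\theta}\br n^{-\gamma}W^2$ with $\gamma=\frac2{p_0}-2\theta>1-\frac2q$. Also $\sum_{m:|m|\le|n|}W^2\lesssim1$ for each $n$. For nonnegative sequences, H\"older's inequality thus yields
\[
\sum_{|m|\le|n|}\br n^{-\gamma}W^2c^1_{k-n}c^2_{k-m-n}c^3_{k-m}
\lesssim\big\|\br n^{-\gamma}c^1_{k-n}\big\|_{\ell^{q'}_n}\Big(\sum_{|m|\le|n|}W^2(c^2_{k-m-n}c^3_{k-m})^q\Big)^{1/q}.
\]
The first factor is $O(\|c^1\|_q)$, because $\br\cdot^{-\gamma}\in\ell^{q/(q-2)}$. The $\ell^q_k$ norm of the second is $O(\|c^2\|_q\|c^3\|_q)$: sum first in $k$, then in $m$, then in $n$. This proves \eqref{coeff}. It also holds with $E_0$ in place of $E$, so $\mathcal F_l$ has trilinear norm $O(\br l^{-\theta})$ for $\|\cdot\|_{E_0}+\eta\|\cdot\|_E$.

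Finally, it suffices to consider $v_i=e^{ij_it}f_i$. With $j=j_1-j_2+j_3$ we have
\[
\cI(v_1,v_2,v_3)(t)=\sum_l\mathcal F_l\int_0^te^{i(l+j)t'}dt'.
\]
On $[0,\tau]$ the scalar integral agrees with a Fourier series whose coefficients have $\ell^1$ norm $O(\min(\tau,|l+j|^{-1}))$. This is explicit if $|l+j|\tau\ge1$. Otherwise multiply by $\chi(t/\tau)$ and use $\|\hat h\|_{\ell^1}\lesssim\|h\|_2^{1/2}\|h\|_{H^1}^{1/2}$. Since $\sum_l\br l^{-\theta}\min(\tau,|l+j|^{-1})\lesssim\tau^\theta$ uniformly in $j$, the proof is complete.
\end{proof}

\begin{proposition}\label{local}
Let $B\ge A\ge1$. There is $\tau=\tau(A)>0$ such that every $u_0$ with $\|u_0\|_{E_0}\le A$ and $\|u_0\|_E\le B$ has a solution on $[0,\tau]$ with $\|u(t)\|_E\le CB$. On this set of data the map $u_0\mapsto U(-t)u(t)\in X_\tau$ is Lipschitz. On any interval, solutions are determined by their data.
\end{proposition}

\begin{proof}
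Take $\eta=A/B$, so that $\|u_0\|_{\tau,\eta}\le2A$. By Proposition \ref{tri}, if $\tau^\theta A^2$ is small, the map $v\mapsto u_0+2i\sigma\cI(v,v,v)$ is a contraction on the ball $\|v\|_{\tau,\eta}\le4A$. This gives existence, the bound and Lipschitz dependence. The norm of $X_\tau$ stays bounded under restriction to subintervals and shifts of the initial time. Hence two solutions that agree at some time agree a little longer, again by Proposition \ref{tri}.
\end{proof}

A smooth solution whose derivatives are all bounded in $L^p$, locally in time, is a solution in the sense of Definition \ref{defsol}. Indeed, $\Box_kv$ and its time derivatives then decay rapidly in $k$.

We turn to the conservation laws, for which we recall the Jost solutions of the Zakharov--Shabat system \cite{FT}. Let $u$ be a Schwartz solution and let $\lambda=\kappa-i\xi$ with $\kappa>0$. The system
\begin{equation}\label{laxx}
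\partial_x\psi_1=-\sigma\bar u\psi_2,\qquad\partial_x\psi_2=u\psi_1-\lambda\psi_2
\end{equation}
has a unique solution with $\psi\to(1,0)$ as $x\to-\infty$. It is holomorphic in $\lambda$, tends to $(1,0)$ uniformly in $x$ as $|\lambda|\to\infty$, and satisfies
\begin{equation}\label{laxt}
\partial_t\psi_1=i\sigma\big(-|u|^2\psi_1+(\lambda\bar u+\bar u_x)\psi_2\big),\qquad
\partial_t\psi_2=i(u_x-\lambda u)\psi_1+i(\lambda^2+\sigma|u|^2)\psi_2 .
\end{equation}
If $\tilde\psi$ belongs to the reflected solution $u(t,-x)$, the Jost solution normalized at $+\infty$ is $\psi^+(t,x,\lambda)=(\sigma\overline{\tilde\psi_2},\overline{\tilde\psi_1})(t,-x,\bar\lambda)$. The Wronskian
\[
a(\lambda)=\psi_1\psi_2^+-\psi_2\psi_1^+=\lim_{x\to+\infty}\psi_1
\]
is independent of $t$ and $x$. We set
\[
H=|\psi_1|^2+\sigma|\psi_2|^2,\qquad F=-\sigma\log H,\qquad\rho=\frac{|\psi_2|^2}H,\qquad j=\frac{2\Im(u\psi_1\bar\psi_2)}H .
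\]

\begin{proposition}\label{identities}
We have $H>0$, the function $-F$ is subharmonic in $\lambda$, and
\begin{equation}\label{cons}
\partial_xF=2\kappa\rho,\qquad(\partial_t+2\xi\partial_x)F=-2\kappa j,\qquad j^2\le4|u|^2\rho(1-\sigma\rho).
\end{equation}
In particular $(\partial_t+2\xi\partial_x)\rho+\partial_xj=0$. If $\sigma=-1$ and $\kappa=1$, then
\begin{equation}\label{rhobound}
\rho(x)\le\int_{-\infty}^xe^{y-x}|u(y)|^2\,dy .
\end{equation}
\end{proposition}

\begin{proof}
From \eqref{laxx} and \eqref{laxt},
\[
H_x=-2\sigma\kappa|\psi_2|^2,\qquad H_t=4\sigma\kappa\xi|\psi_2|^2+4\sigma\kappa\Im(u\psi_1\bar\psi_2).
\]
If $\sigma=1$, then $H>0$ because $\psi\ne0$, and $\log H$ is subharmonic because $\psi$ is holomorphic. If $\sigma=-1$, then $H$ increases from $1$, and $-\log H=-\log|\psi_1|^2-\log(1-|\psi_2/\psi_1|^2)$ is subharmonic. The relations \eqref{cons} follow, since $|\psi_1|^2/H=1-\sigma\rho$. For $\sigma=-1$ and $\kappa=1$ we find
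\[
\rho_x\le2|u|\sqrt{\rho(1+\rho)}-2\rho(1+\rho)\le|u|^2-\rho,
\]
which gives \eqref{rhobound}.
\end{proof}

For the rest of this section let $2\le p\le\infty$, $2\le q<\infty$ and $s=\frac12+\frac1{6q}$. Put $\omega(x)=\operatorname{sech}(x/10)$, $\omega_y=\omega(\cdot-y)$, $f_\xi=e^{-i\xi x}f$ and $\|f\|_{ul}=\sup_y\|\omega_yf\|_{H^s}$. Smallness will be measured by
\[
\Theta(f)=\sup_{y,\xi}\|\omega_yf_\xi\|_{H^{3s-2}} .
\]
Since $s>\frac12$, the Sobolev product law and a partition of unity give
\begin{equation}\label{product}
\|f\|_\infty\lesssim\|f\|_{ul},\qquad\|fg\|_{H^r}\lesssim\|f\|_{ul}\|g\|_{H^r}\quad(|r|\le s).
\end{equation}
Moreover, for $b\in\{1,2,3\}$, $|r|\le2$ and uniformly in $\kappa\ge1$,
\begin{equation}\label{resolvent}
\|\omega_y^b(\partial_x+\kappa)^{-1}f\|_{H^{r+1}}\lesssim\|\omega_y^bf\|_{H^r}.
\end{equation}
Indeed, $g=(\partial_x+\kappa)^{-1}f=\int_0^\infty e^{-\kappa h}f(\cdot-h)\,dh$, and translation by $h$ costs a factor $O(e^{3h/10})$ in the weighted norm. So $\kappa\|\omega_y^bg\|_{H^r}\lesssim\|\omega_y^bf\|_{H^r}$, and $g'=f-\kappa g$ supplies the derivative.

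The next proposition concerns a fixed time. Write $\rho_\kappa,j_\kappa$ for $\rho,j$ at $\lambda=\kappa-i\xi$, and define
\[
Q(y,\xi)=\int\omega_y^4(\rho_1-\rho_2)\,dx,\qquad J(y,\xi)=\int\omega_y^4(j_1-j_2)\,dx,
\]
\[
\cE(y,\xi)=\|\omega_yu_\xi\|_{H^{-s}}^2,\qquad\cE_0(y,\xi)=\|\omega_y^2u_\xi\|_{H^{-2}}^2 .
\]

\begin{proposition}\label{riccati}
Let $u\in\cS$ and let $\Theta(u)$ be sufficiently small. For all $\kappa\ge1$ and $\xi\in\R$, neither $\psi_1$ nor $a(\lambda)$ vanishes, and $w=e^{-i\xi x}\psi_2/\psi_1$ satisfies
\begin{equation}\label{ric}
w'+\kappa w=u_\xi+\sigma\overline{u_\xi}w^2,\qquad\|w\|_\infty\le\tfrac12,\qquad\|\omega_yw\|_2^2\lesssim\cE(y,\xi).
\end{equation}
Furthermore
\begin{equation}\label{QJ}
\cE_0\lesssim|Q|+\Theta(u)^2\cE,\qquad|Q|+|J|\lesssim\cE .
\end{equation}
\end{proposition}

\begin{proof}
Replacing $u$ by $u_\xi$, we may take $\xi=0$. We drop the index $y$. By \eqref{product} and \eqref{resolvent}, the map $w\mapsto(\partial_x+\kappa)^{-1}(u+\sigma\bar uw^2)$ is a contraction on a ball $\|w\|_{ul}\le C\Theta(u)$. Its fixed point tends to $0$ at $-\infty$. Hence $(1,w)\exp(-\sigma\int_{-\infty}^x\bar uw)$ solves \eqref{laxx} with the right limit and equals $\psi$. So $\psi_1$ and $a$ do not vanish. The same two inequalities give $\|\omega w\|_{H^{r+1}}\lesssim\|\omega u\|_{H^r}$ for $r=-s$ and $r=s-1$. This proves \eqref{ric}.

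Let $Y=\|\omega u\|_{H^{s-1}}$ and $\ell=(\partial_x+\kappa)^{-1}u$. Then
\[
\|\omega w\|_{H^s}+\|\omega\ell\|_{H^s}\lesssim Y,\qquad
\|\omega^3(w-\ell)\|_{H^s}\lesssim\|(\omega\bar u)(\omega w)^2\|_{H^{s-1}}\lesssim Y^3 .
\]
We have $\rho=|w|^2/(1+\sigma|w|^2)$ and $j=2\Im(u\bar w)/(1+\sigma|w|^2)$. The Neumann series gives $\|(1+\sigma|w|^2)^{-1}\|_{ul}\lesssim1$. Pairing $H^{s-1}$ with $H^s\subset H^{1-s}$ in the second integral below, we get
\[
\Big|\int\omega^4(\rho-|\ell|^2)\Big|+\Big|\int\omega^4\big(j-2\Im(u\bar\ell)\big)\Big|\lesssim Y^4\le\Theta(u)^2\cE .
\]
The last inequality holds because $s-1$ is the midpoint of $-s$ and $3s-2$.

It remains to treat the quadratic terms. Let $\ell_1,\ell_2$ correspond to $\kappa=1,2$, and put $g=\ell_1-\ell_2$. Then $\ell_1=g'+2g$, $\ell_2=g'+g$ and $u=(\partial_x+1)(\partial_x+2)g$. Since $|(\omega^4)'|\le\frac25\omega^4$,
\[
\int\omega^4(|\ell_1|^2-|\ell_2|^2)=\int\big(3\omega^4-(\omega^4)'\big)|g|^2\sim\|\omega^2g\|_2^2\sim\cE_0 .
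\]
The last equivalence follows from \eqref{resolvent} in one direction and from the Leibniz rule in the other. Also $|\int\omega^4u\bar g|\le\|\omega^2u\|_{H^{-1}}\|\omega^2g\|_{H^1}\lesssim\cE$ and $\cE_0\lesssim\cE$. This proves \eqref{QJ}.
\end{proof}

Let $\phi_R(y)=\frac{R}{\pi(R^2+y^2)}$ be the Poisson kernel, and note that $|\phi_R'|\le\phi_R/R$. Convolutions with $\phi_R$ are taken in $y$. Let $\cL=L^{q/2}_\xi L^{p/2}_y$, with the $y$ norm taken first. For $R\ge1$ we define the averaged modulation norm
\[
N_R(f)=\big\|\phi_R*|V_\omega f|^2\big\|_\cL^{1/2}.
\]
We write $f^\kappa(x)=\kappa^{-1}f(x/\kappa)$. If $u$ is a solution, so is $u^\kappa(t,x)=\kappa^{-1}u(t/\kappa^2,x/\kappa)$. For $\kappa\ge1$ a block of $f^\kappa$ meets $O(\kappa)$ blocks of $f$, and a block of $f$ meets $O(1)$ blocks of $f^\kappa$. Hence
\begin{equation}\label{dilation}
\|f^\kappa\|_{M_{\infty,q}}\lesssim\kappa^{-1/q}\|f\|_{M_{\infty,q}},\qquad\|f\|_{M_{p,q}}\lesssim\kappa^2\|f^\kappa\|_{M_{p,q}}.
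\end{equation}

\begin{proposition}\label{averaged}
For $f\in\cS$ the following hold, uniformly in $R\ge1$.

\textup{(i)} $\|\phi_R*\cE\|_\cL\sim\|\phi_R*\cE_0\|_\cL\sim N_R(f)^2$, where $\cE,\cE_0$ are formed with $f$.

\textup{(ii)} $\|f\|_{M_{p,q}}^2\lesssim RN_R(f)^2$ and $\Theta(f)^2\lesssim\|f\|_{M_{\infty,q}}^2\lesssim R^{1-2/p}N_R(f)^2$.

\textup{(iii)} $N_R(f^\kappa)^2\lesssim\kappa^{-1+2/p-2/q}\|f\|_{M_{p,q}}^2$ for $1\le\kappa\le R$.

\textup{(iv)} If $(p,q)=(\infty,2)$, then $\int_I|f|^2\lesssim(|I|+R)N_R(f)^2$ for every interval $I$.
\end{proposition}

\begin{proof}
For nonzero windows $g,h$ one has $|V_gf|\lesssim|V_hf|*|V_gh|$ on $\R^2$ \cite[Lemma 11.3.3]{Gr}. By the Cauchy--Schwarz inequality,
\begin{equation}\label{window}
|V_gf|^2\lesssim\big(\br y^{-2}\br\xi^{-4}\big)*|V_hf|^2 .
\end{equation}
So a change of window gives a norm equivalent to $N_R$, uniformly in $R$. For real $g$, Plancherel's theorem gives
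\begin{equation}\label{planch}
2\pi\|g(\cdot-y)f_\xi\|_{H^r}^2=\big(\br\cdot^{2r}*_\xi|V_gf|^2\big)(y,\xi).
\end{equation}
Young's inequality gives the upper bounds in (i), since $2s>1$. The lower bounds follow from $|V_\omega f|^2\lesssim\br y^{-2}*_y\cE_0\lesssim\br y^{-2}*_y\cE$, which is \eqref{window} with $h=\omega^2$.

Since $\br y^{-2}\lesssim R\phi_R$, \eqref{window} implies $|V_\omega f|^2\lesssim R\br\xi^{-4}*_\xi\phi_R*|V_\omega f|^2$. This gives the first bound in (ii). It also gives the last one, because $\phi_R*|V_\omega f|^2$ changes by at most a factor $e$ over distance $R$, so that its supremum in $y$ is at most $CR^{-2/p}$ times its $L^{p/2}$ norm. The bound for $\Theta$ follows from \eqref{planch} and H\"older's inequality, as $\br\xi^{6s-4}=\br\xi^{-1+1/q}\in L^{(q/2)'}$.

For (iii) use a real even window $g$ with spectrum in $[-1,1]$. Then
\[
|V_gf^\kappa(\kappa x,\xi)|=\kappa^{-1}\Big|\sum_{|k-\kappa\xi|\le2\kappa}h_k(x)\Big|,\qquad h_k=\big(\kappa g(\kappa\,\cdot)e^{i\kappa\xi\cdot}\big)*\Box_kf .
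\]
Put $L=R/\kappa\ge1$. The product $h_k\bar h_l$ has spectrum within distance $2$ of $k-l$, and $\hat\phi_L=e^{-L|\cdot|}$. Therefore $\|\phi_L*(h_k\bar h_l)\|_{p/2}\lesssim e^{-|k-l|}\|\Box_kf\|_p\|\Box_lf\|_p$. It follows that
\[
\big\|\phi_R*|V_gf^\kappa|^2\big\|_{L^{p/2}_y}\lesssim\kappa^{-2+2/p}\sum_{|k-\kappa\xi|\le2\kappa}\|\Box_kf\|_p^2
\lesssim\kappa^{-1+2/p-2/q}\Big(\sum_{|k-\kappa\xi|\le2\kappa}\|\Box_kf\|_p^q\Big)^{2/q}.
\]
Taking the $L^{q/2}_\xi$ norm proves (iii). For (iv) note that $2\pi\,\phi_R*\omega^2*|f|^2\le N_R(f)^2$ and that $\phi_R*\omega^2\gtrsim R^{-1}$ on $[-R,R]$.
\end{proof}

\begin{proposition}\label{almost}
There is $\varepsilon_0>0$, small enough for Proposition \ref{riccati}, with the following property. If $R\ge1$, $0\le t_1\le R$, and $u$ is a Schwartz solution with $\Theta(u(t))\le\varepsilon_0$ on $[0,t_1]$, then $N_R(u(t))\lesssim N_R(u(0))$ on $[0,t_1]$.
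\end{proposition}

\begin{proof}
By Proposition \ref{identities}, $(\partial_t+2\xi\partial_y)Q+\partial_yJ=0$. Hence
\[
\phi_R*Q(t,y+2\xi t,\xi)=\phi_R*Q(0,y,\xi)-\int_0^t\phi_R'*J(t',y+2\xi t',\xi)\,dt' .
\]
The norm of $\cL$ is invariant under shifts in $y$ that depend on $\xi$. By \eqref{QJ}, the inequality $\cE_0\lesssim|Q|+\varepsilon_0^2\cE$ holds. It remains true with $Q$ in place of $|Q|$, since the proof of \eqref{QJ} shows that $Q\ge c\cE_0-C\varepsilon_0^2\cE$. Convolving this with $\phi_R$ and using Proposition \ref{averaged}(i), we get
\[
N_R(u(t))^2\lesssim N_R(u(0))^2+\varepsilon_0^2N_R(u(t))^2+\frac1R\int_0^tN_R(u(t'))^2\,dt' .
\]
Absorb the middle term and apply Gronwall's inequality.
\end{proof}

\section{proof of theorem \ref{main}}

It suffices to consider times in $[0,T]$ with $T\ge1$. In the first two steps $u$ is a nonzero Schwartz solution, and $R=\kappa^2T$ for a scale $\kappa\ge1$ to be chosen.

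\medskip
\noindent\textbf{Step 1: a priori bound for $p,q\ge2$ and $\frac1p+\frac1q>\frac12$.}
Suppose that $\Theta(u^\kappa(t))\le\varepsilon_0$ on $[0,t_1]\subset[0,R]$. By Propositions \ref{averaged} and \ref{almost}, on this interval
\[
\Theta(u^\kappa(t))^2\lesssim R^{1-2/p}N_R(u_0^\kappa)^2\lesssim T^{1-2/p}\kappa^{1-2/p-2/q}\|u_0\|_{M_{p,q}}^2 .
\]
At $t=0$ this bound needs no hypothesis. The exponent of $\kappa$ is negative, so for $\kappa=C(T+\|u_0\|_{M_{p,q}})^C$ we obtain $\Theta(u^\kappa(t))\le\varepsilon_0/2$. By continuity we may take $t_1=R$. Now \eqref{dilation} and Proposition \ref{averaged}(ii),(iii) give
\begin{equation}\label{poly}
\sup_{[0,T]}\|u(t)\|_{M_{p,q}}\le C\big(T+\|u_0\|_{M_{p,q}}\big)^C .
\end{equation}

\medskip
\noindent\textbf{Step 2: a priori bound for $(p,q)=(\infty,2)$.}
We show that $\sup_{[0,T]}\|u(t)\|_{M_{\infty,2}}$ is bounded in terms of $T$ and an upper bound for $\|u_0\|_{M_{\infty,2}}$. By \eqref{dilation} we may rescale and assume that $\|u_0\|_{M_{\infty,2}}$ is smaller than an absolute constant. Then $\Theta(u_0^\kappa)\le\varepsilon_0/2$ for all $\kappa\ge1$. By \eqref{planch} we may also assume that
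\[
\nu(\xi)=\sup_y\|\omega_y(u_0)_\xi\|_{H^{-s}}^2\quad\text{satisfies}\quad0<\nu\le1,\qquad\int\nu\,d\xi\le1 .
\]
Let $\mu=cT^{-18}$, where $c$ is a small absolute constant. For $\kappa=\mu^{-3i}$, $i=1,\dots,\lceil1/\mu\rceil$, the sets $\{\mu\le\kappa\nu\le1/\mu\}$ are disjoint. We fix one of these values of $\kappa$ for which
\begin{equation}\label{pigeon}
\int_{\{\mu\le\kappa\nu\le1/\mu\}}\nu\,d\xi\le\mu .
\end{equation}
Suppose that $T_1\le T$ and $\Theta(u^\kappa(t))\le\varepsilon_0$ on $[0,\kappa^2T_1]$. We shall improve this bound to $\varepsilon_0/2$. Propositions \ref{averaged} and \ref{almost} give $N_R(u^\kappa(t))^2\lesssim\kappa^{-2}$. By Proposition \ref{averaged}(iv), in the original variables,
\begin{equation}\label{mass}
\int_I|u(t)|^2\,dx\lesssim|I|+\kappa T\qquad\text{for all intervals }I\text{ and all }t\le T_1 .
\end{equation}

\emph{A subharmonic function.} Let $H^+,F^+,\rho^+,j^+$ be the quantities $H,F,\rho,j$ of the reflected solution, evaluated at $(t,-x,\bar\lambda)$. They satisfy \eqref{cons}, except that $\partial_xF^+=-2(\Re\lambda)\rho^+$. By Proposition \ref{riccati} at $t=0$, the function $a$ has no zeros in $\Re\lambda\ge1$. For such $\lambda$ and $x_1\le x_2$ define
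\[
D(t,x_1,x_2,\lambda)=\sigma\log\frac{H(t,x_1)H^+(t,x_2)}{|a(\lambda)|^2}=-F(t,x_1)-F^+(t,x_2)-\sigma\log|a(\lambda)|^2 .
\]
We have $D(t,x,x,\lambda)\ge0$. For $\sigma=1$ this is the Cauchy--Schwarz inequality $|a|^2\le HH^+$. For $\sigma=-1$ it is the reverse inequality $|a|^2\ge(|\psi_1\psi_2^+|-|\psi_2\psi_1^+|)^2\ge HH^+$. For every $x\in[x_1,x_2]$,
\begin{equation}\label{Dsplit}
D(t,x_1,x_2,\lambda)=D(t,x,x,\lambda)+2\Re\lambda\Big(\int_{x_1}^x\rho+\int_x^{x_2}\rho^+\Big).
\end{equation}
So $D$ increases with the interval $[x_1,x_2]$ and dominates $2\Re\lambda\int_{x_1}^{x_2}\rho$. By Proposition \ref{identities}, $D$ is subharmonic in $\Re\lambda>1$. It is continuous up to the boundary and tends to $0$ at infinity. It is therefore bounded by the Poisson integral of its boundary values, and we obtain
\begin{equation}\label{poisson}
\kappa\int_x^{x+1}\rho(t,y,\kappa-i\xi_0)\,dy\le\int\phi_{\kappa-1}(\xi_0-\xi)\,D(t,x,x+1,1-i\xi)\,d\xi .
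\end{equation}

\emph{The boundary values.} Let $\lambda=1-i\xi$. At $t=0$, Proposition \ref{riccati} applies to $u_0$ and to its reflection. The ratios $r=\psi_2/\psi_1$ and $r^+=\psi_1^+/\psi_2^+$ thus have modulus at most $\frac12$, and their squared $L^2$ norms on unit intervals are $O(\nu(\xi))$. Also
\[
D(0,x,x,\lambda)=\sigma\log\frac{(1+\sigma|r|^2)(1+\sigma|r^+|^2)}{|1-rr^+|^2}\lesssim|r|^2+|r^+|^2 .
\]
Averaging \eqref{Dsplit} over $x$ gives
\begin{equation}\label{Dzero}
D(0,x_1,x_2,\lambda)\lesssim(x_2-x_1)\,\nu(\xi)\qquad\text{if }x_2-x_1\ge1 .
\end{equation}

Up to time $T_1$ we have $1-\sigma\rho\lesssim\kappa T$ and $1-\sigma\rho^+\lesssim\kappa T$. This is trivial for $\sigma=1$, and for $\sigma=-1$ it follows from \eqref{rhobound} and \eqref{mass}. So for any $L\ge1$ the last relation in \eqref{cons} gives
\begin{equation}\label{flux}
|j|\le\frac LT\rho+C\frac{\kappa T^2}L|u|^2,\qquad|j^+|\le\frac LT\rho^++C\frac{\kappa T^2}L|u|^2 .
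\end{equation}
Fix $t\le T_1$, $x\in\R$ and $h\in[0,L]$. For $0\le t'\le t$ consider the shrinking interval with endpoints
\[
x_1(t')=x-h-\Big(2\xi+\frac LT\Big)(t-t'),\qquad x_2(t')=x+1+h-\Big(2\xi-\frac LT\Big)(t-t').
\]
By \eqref{cons} and \eqref{flux},
\begin{align*}
\frac d{dt'}D(t',x_1,x_2,\lambda)&=2\Big(j-\frac LT\rho\Big)(t',x_1)+2\Big(j^+-\frac LT\rho^+\Big)(t',x_2)\\
&\le C\frac{\kappa T^2}L\big(|u(t',x_1)|^2+|u(t',x_2)|^2\big).
\end{align*}
At $t'=t$ the interval contains $[x,x+1]$, and at $t'=0$ its length is at most $5L$. We integrate in $t'$, average over $h$, and use \eqref{Dzero} and \eqref{mass}. The result is
\[
D(t,x,x+1,1-i\xi)\lesssim L\nu(\xi)+\frac{\kappa T^3}L\cdot\frac{L+\kappa T}L .
\]
The length $L$ may depend on $\xi$. With $z=\kappa\nu(\xi)\le\kappa$ we choose $L=\kappa Tz^{-1/3}\ge1$ and get
\begin{equation}\label{concave}
D(t,x,x+1,1-i\xi)\lesssim T^2\big(z^{1/3}+z^{2/3}\big).
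\end{equation}

\emph{Closing the bootstrap.} Considering the ranges $z<\mu$, $z>1/\mu$ and $\mu\le z\le1/\mu$ separately, we find
\[
z^{1/3}+z^{2/3}\le2\mu^{1/3}+2\mu^{1/3}z+2\mu^{-2/3}z\,\mathbf 1_{\{\mu\le z\le1/\mu\}} .
\]
The kernel $\phi_{\kappa-1}$ has integral $1$ and is at most $1/\kappa$. So \eqref{poisson}, \eqref{concave} and \eqref{pigeon} give
\[
\kappa\int_x^{x+1}\rho(t,y,\kappa-i\xi)\,dy\lesssim T^2\mu^{1/3}\qquad\text{for all }x,\xi\text{ and }t\le T_1 .
\]
The density of $u^\kappa$ at $(\kappa^2t,\kappa y,\lambda)$ equals that of $u$ at $(t,y,\kappa\lambda)$. Let $w$ be the function that Proposition \ref{riccati} associates with $u^\kappa$ and $\lambda=1-i\xi$. Since $|w|\le\frac12$, the last estimate and \eqref{mass} imply
\[
\|\omega_y^{1/2}w\|_2\lesssim T\mu^{1/6},\qquad\|\omega_y^{1/2}u^\kappa\|_2\lesssim T^{1/2}.
\]
The equation in \eqref{ric} and the embedding $L^1\subset H^{-1}$ now give
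\[
\|\omega_y(u^\kappa)_\xi\|_{H^{-1}}\lesssim\|\omega_yw\|_2+\|\omega_yu^\kappa w\|_1\lesssim T^{3/2}\mu^{1/6}.
\]
Here $3s-2=-\frac14$, so interpolation with the $L^2$ bound yields $\Theta(u^\kappa)\lesssim T^{3/4}\mu^{1/24}=c^{1/24}$. For small $c$ this is at most $\varepsilon_0/2$. By continuity we may take $T_1=T$. Finally, \eqref{dilation} and Proposition \ref{averaged}(ii) give
\[
\sup_{[0,T]}\|u(t)\|_{M_{\infty,2}}^2\lesssim\kappa^4T\le\exp(CT^{19}),
\]
because $\kappa\le\mu^{-3\lceil1/\mu\rceil}$.

\medskip
\noindent\textbf{Step 3: proof of (a).}
Steps 1 and 2 cover every space $E_0$ that occurs in Proposition \ref{local}. Suppose first that $p<\infty$, and consider Schwartz data in a ball of $E$. Their solutions are bounded in $E_0$ on $[0,T]$ by some $A\ge1$. Applying Proposition \ref{local} on consecutive intervals of length $\tau(A)$, we see that they are bounded in $E$ and depend on the data in a Lipschitz manner, in $X_\tau$ on each interval. Since $\cS$ is dense, passing to the limit gives a solution for every datum in $E$, with the same estimates and with \eqref{poly} where it applies. Uniqueness is part of Proposition \ref{local}.

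If $p=\infty$, then $q\le2$, and we use the dense class of bounded functions with compact spectrum. The same argument applies once we know that such a datum $u_0$ has a smooth solution on $[0,T]$, with bounded derivatives, that obeys the bound of Step 2.

Choose $\zeta\in\cS$ with $\zeta(0)=1$ and spectrum in $[-1,1]$, and let $u_n$ be the Schwartz solution with datum $\zeta(x/n)u_0(x)$. These data have $M_{\infty,2}$ norm at most $C\|u_0\|_{M_{\infty,2}}$. They are uniformly bounded and have spectrum in a fixed compact set, so each of their derivatives is bounded in $M_{\infty,1}$. Step 2 and Proposition \ref{local} with $E=M_{\infty,1}$ bound $u_n$ in $C([0,T];M_{\infty,1})$, uniformly in $n$. The algebra property and Gronwall's inequality then bound each $\partial_x^iu_n$ in the same space, by induction on $i$.

By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly, with all derivatives, to a solution $u$ with datum $u_0$ and bounded derivatives. Along it $\Box_ku_n(t)\to\Box_ku(t)$ pointwise. Fatou's lemma gives $\|u(t)\|_{M_{\infty,2}}\le\liminf\|u_n(t)\|_{M_{\infty,2}}$, as required. This proves (a).

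\medskip
\noindent\textbf{Step 4: proof of (b).}
We let many small, fast wave trains pass through a fixed bump and shift its phase. Choose $f\in\cS$ with spectrum in $[-1,1]$ and $f(0)\ne0$. For large $n$ put
\[
K_n=\{k\equiv10\ (\mathrm{mod}\ 30):n\le k\le n^2\},\qquad L_n=\sum_{k\in K_n}\frac1k\sim\log n,
\]
\[
f_k(x)=e^{ikx}f(x/k),\qquad g_n=L_n^{-1/2}\sum_{k\in K_n}k^{-1/2}f_k .
\]
Then $\|g_n\|_{M_{\infty,2}}\lesssim1$. Since $q(\frac1p-\frac12)\le-1$ and $q>2$,
\[
\|g_n\|_{M_{p,q}}^q\lesssim L_n^{-q/2}\sum_{k\in K_n}k^{q(\frac1p-\frac12)}\le L_n^{1-q/2}\to0 .
\]
Let $u$ and $u_n$ have the data $\varepsilon f$ and $\varepsilon(f+g_n)$, where $\varepsilon>0$ is small and fixed. Apply Proposition \ref{tri} in $X^{\infty,2}_t$, $0<t\le1$. For $h=f$ and for $h=f+g_n$, the solution with datum $\varepsilon h$ is the image under $U(t)$ of
\[
\varepsilon h+2i\sigma\varepsilon^3\cI(h,h,h)(t)+O(t\varepsilon^5),
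\]
where the error is measured in $M_{\infty,2}$ and is uniform in $n$.

We pair with $f$. The choice of residue class makes $\langle g_n,f\rangle$ vanish. Among the cubic terms containing $g_n$, it leaves only those in which some $f_k$ meets its own conjugate. Thus
\[
\langle u_n(t)-u(t),U(t)f\rangle=\frac{4i\sigma\varepsilon^3}{L_n}\sum_{k\in K_n}\frac1k\int_0^t\!\!\int_\R|U(t')f_k|^2|U(t')f|^2\,dx\,dt'+O(t\varepsilon^5).
\]
By Galilean invariance and scaling, $|U(t')f_k(x)|=|(U(t'/k^2)f)(x/k-2t')|$. This converges boundedly to $|f(-2t')|$ as $k\to\infty$. The double integral therefore tends to $\|f\|_2^2\int_0^t|f(-2t')|^2dt'$, which is at least $ct$ on $(0,1]$. If $\varepsilon$ is small enough, then
\[
\liminf_{n\to\infty}|\langle u_n(t)-u(t),U(t)f\rangle|\ge t(4c\varepsilon^3-C\varepsilon^5)>0
\]
for every $t\in(0,1]$. This proves (b) and completes the proof of Theorem \ref{main}. \qed

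\end{document}
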